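\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{conv}[equation]{Convention}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\K}{\mathrm{K}}
\newcommand{\tc}{\mathrm{TC}}
\newcommand{\Ka}{K^{\mathrm{alg}}}
\newcommand{\Qc}{\mathbb{Q}^{(\mathfrak{c})}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
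\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HM}{H_{\mathcal{M}}}

\title{Integral Algebraic $K$-theory of Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the even algebraic $K$-groups of a $p$-adic local field, and the torsion subgroups of all its $K$-groups, extending the theorem of Moore and Merkurjev on $\K_2$ to every degree. The proof shows that the topological cyclic homology of the ring of integers is generated, in all degrees $\geq2$ at once, by the $K$-theory of a single number field.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $p$ is a prime and $K$ is an extension of $\Qp$ of finite degree $d$. The $p$-completed $K$-theory of $K$ is known. In degrees $n\geq2$ it agrees with $\tc_n(\OK;\Zp)$, whose mod $p$ version is computed by Liu and Wang \cite{LW} for all $p$ and $K$. The purpose of this paper is to pass from the completed groups to the groups $\K_n(K)$ themselves.

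The two are related by the exact sequence
\begin{equation}\label{E:intro}
0\to \Ext(\Qp/\Zp,\K_n(K))\to \tc_n(\OK;\Zp)\to \Hom(\Qp/\Zp,\K_{n-1}(K))\to0.
\end{equation}
For $n=2i-1\geq3$ the middle term has rank $d$, and the completed theory does not say how this rank is shared between the outer terms. Thus $\K_{2i-2}(K)$ could contain up to $d$ copies of $\Qp/\Zp$. Merkurjev \cite{Me} proved that $\K_2(K)$ contains none. In higher degrees the question is recorded as open in \cite[\S VI.7]{We}. We will show that the right-hand term of (\ref{E:intro}) always vanishes.

To do so one has to produce elements of $\K_{2i-1}(K)$ whose traces span a module of rank $d$. By a rigidity argument (Appendix \ref{S:app}), every such trace comes, up to torsion, from a number field contained in $K$. The problem is therefore global. For a totally imaginary number field $F\subset K$ and $i\geq 2$, the Lichtenbaum--Quillen isomorphisms give a commutative square
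\begin{equation}\label{E:square}
\vcenter{\xymatrix{
\K_{2i-1}(\OF)\otimes\Zp \ar[r]\ar[d]_{\cong} & \tc_{2i-1}(\OK;\Zp)\ar[d]^{\cong}\\
H^1(\OF[1/p],\Zp(i))\ar[r] & H^1(K,\Zp(i)),
}}
\end{equation}
and we need an $F$ for which the lower arrow has finite cokernel. It turns out that the corresponding statement holds for every Galois representation. In \S\ref{S:approx} we prove the following.

\begin{thm}\label{T:approx}
Let $F$ be a number field, let $v$ be a place of $F$ above $p$, and let $V$ be a finite-dimensional continuous $\Qp$-representation of $G_F$ which is unramified at almost all places. Then there are a finite extension $F'$ of $F$ contained in $F_v$ and a finite set $S'$ of primes of $F'$ such that
\[
H^1(\cO_{F'}[1/S'],V)\to H^1(F_v,V)
\]
is surjective.
\end{thm}

With finite coefficients, one may obtain surjectivity by allowing ramification at more primes. This is of no use for $V=\Qp(i)$ with $i\geq2$, because the global group does not change when $S'$ grows. Instead we twist $V$ by a character $\psi\chi$ which is trivial at $v$, where $\psi$ has order prime to $p$ and $\chi^p=1$. The twist by $\chi$ does not affect the residual representation, but it moves the local conditions of the residual Selmer groups at the primes where $\chi$ ramifies. In \S\ref{S:selmer} we choose these primes one at a time, until the Selmer groups which obstruct surjectivity vanish. The role of $\psi$ is to make the necessary Chebotarev conditions compatible.

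Since only finitely many residual representations occur among the Tate twists, one character serves all weights. This leads to the following statement.

\begin{thm}\label{T:global}
Let $r$ be the smallest prime not dividing $p(p-1)$. There is a number field $F$, dense in $K$ and of degree at most $2rp(d+2)$, such that the cyclotomic trace induces a surjection
\[
\K_n(\OF)\otimes\Zp\to\tc_n(\OK;\Zp)
\]
for every $n\geq2$.
\end{thm}

We can now state the main result. For $i\geq1$, let $w_i(K)$ be the order of the finite cyclic group $H^0(K,\Q/\Z(i))$, and let $w_i^{(p)}(K)$ be its $p$-part. Write $\Qc$ for a $\Q$-vector space whose dimension is the cardinality of the continuum, and $\Ka$ for the field of algebraic numbers in $K$.

\begin{thm}\label{T:main}
The following statements hold for every $p$ and $K$.
\begin{enumerate}
\item[(1)] For $i\geq1$,
\[
\K_{2i}(K)\cong \Z/w_i(K)\oplus\Qc,\qquad \K_{2i}(\OK)\cong \Z/w^{(p)}_i(K)\oplus\Qc.
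\]
\item[(2)] For $i\geq2$,
\[
\K_{2i-1}(\OK)=\K_{2i-1}(K)\cong \Z/w_i(K)\oplus A_i(K)\oplus\Qc,
\]
where $A_i(K)$ is the image of $\K_{2i-1}(\Ka)$ in $\tc_{2i-1}(\OK;\Zp)/\mathrm{torsion}\cong\Zp^d$. The group $A_i(K)$ is countable and dense, and $\Zp^d/A_i(K)$ is uniquely divisible.
\item[(3)] For $i\geq1$, we have $\K_{2i}(\Ka)\cong\Z/w_i(K)$.
\end{enumerate}
In particular, every $K$-group of $K$ has finite torsion subgroup.
\end{thm}

\begin{rem}
For example, if $p$ is odd and $i\geq1$, then $\K_{2i}(\Zp)$ is uniquely divisible unless $p-1$ divides $i$. In the latter case its torsion subgroup is cyclic of order $p^{1+v_p(i)}$.
\end{rem}

\begin{rem}
Part (3) is a principal ideal theorem for even $K$-groups, with a local condition. Let $F$ be a number field and $v$ a finite place. An element of $\K_{2i}(F)$ dies in some finite extension of $F$ inside $F_v$ if and only if its image in the finite group $\K_{2i}(F_v;\Zhat)$ is zero.
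\end{rem}

\begin{rem}
The one thing that Theorem \ref{T:main} leaves undetermined about the abstract groups is the isomorphism class of $A_i(K)$. Its rank is governed by the $\Q$-linear relations among $p$-adic regulators of number fields, and we prove nothing about these beyond the lower bound $d$.
\end{rem}

In \S\ref{S:orders} we extend the comparison with $\tc$ to all $p$-adic orders in semisimple algebras, including group rings of finite groups, and we show that the integral homology of $\SL(\OK)$ has finite $p$-primary torsion in each degree. In \S\ref{S:motivic} we show that every mixed Tate representation of $G_K$ comes from a mixed Tate motive with $\Qp$-coefficients over one fixed number field. We also explain what Theorem \ref{T:approx} gives for varieties of higher dimension; that last result is conditional on a conjecture of Bloch and Kato.

\medskip

The decomposition $\K_2(K)=\mu(K)\oplus(\text{divisible group})$ is due to Moore \cite{Mo}, and the theorem of Merkurjev quoted above says that the divisible summand is torsion free. The work on higher $K$-groups has concerned their completions. The ranks of the continuous $K$-groups were found by Wagoner \cite{Wa}, and Panin \cite{Pa} identified these groups with completed $K$-theory. Trace methods then gave the $p$-adic theory for $\Qp$ \cite{BM}, \cite{Ro}, and for all $K$ when $p$ is odd \cite{HM03}. The prime $2$ was treated by motivic methods in \cite{RW}, and the descent spectral sequence of \cite{LW} covers all cases uniformly. These works describe the right-hand column of (\ref{E:square}), and we use them as input. What is new here is the surjectivity of the rows.

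\subsection*{Relation with other works}
The method of \cite{LW} has been developed into computations of the $K$-groups of the finite quotients of $\OK$ by Antieau--Krause--Nikolaus \cite{AKN}, Hahn--Levy--Senger \cite{HLS} and Krause--Senger \cite{KS}. In the limit these describe the middle term of (\ref{E:intro}), and they do not separate the outer terms.

\smallskip

If $i\geq3$ is odd and $F$ is totally real, then the source and target of
\[
\K_{2i-1}(\OF)\otimes\Zp\to\bigoplus_{w\mid p}H^1(F_w,\Zp(i))
\]
have the same rank. Schneider's analogue of the Leopoldt conjecture \cite{Sch} predicts that the cokernel is finite, which would settle our question for such $i$. For $F=\Q$, however, the conjecture already amounts to the non-vanishing of a $p$-adic zeta value at $i$. We avoid it by proving what is needed for one well-chosen twist. When $K$ is abelian over $\Qp$, one also has Soul\'e's explicit cyclotomic elements \cite{So81}. The same restriction on $K$ appears in Asakura's theorem on the $p$-adic regulator of Tate curves \cite{As}. Our argument uses no explicit elements.

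\smallskip

The technique of lowering a Selmer rank by twisting with characters of order $p$ is taken from the work of Mazur and Rubin on abelian varieties \cite{MR10}, \cite{MR18}. The local conditions which arise are of the transverse type used in \cite{MR04}. Lemma \ref{L:character} is a standard consequence of class field theory; see \cite{GM}. The rigidity argument of Appendix \ref{S:app} is also standard, and parallels those in \cite{Be} and \cite{Su}.

\subsection*{Notation and conventions}
For a field $F$, we write $G_F$ for its absolute Galois group and $\omega$ for the mod $p$ cyclotomic character. Suppose $F$ is a number field. We write $G_w\subset G_F$ for a decomposition group at a place $w$, and $c_w$ for the restriction to $G_w$ of a cohomology class $c$. If $S$ is a finite set of primes containing those above $p$, then $G_S$ is the Galois group of the maximal extension of $F$ unramified at all primes outside $S$, and $H^j(\OF[1/S],-)=H^j(G_S,-)$ for $p$-adic coefficients. All Galois cohomology is continuous.

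We write $\K_n(R;\Z_\ell)$ for the homotopy groups of the $\ell$-completion of $\K(R)$, and $\K_n(R;\Zhat)$ for their product over all primes $\ell$. The groups $\K_n(R)$, and the homology and cohomology of $\SL(R)$, are always formed with $R$ regarded as a discrete ring.

\section{$K$-theory with adic coefficients}\label{S:adic}

This section collects the known results that we need. For any ring $R$ and any prime $\ell$, there is a natural exact sequence of $\Z_\ell$-modules
\begin{equation}\label{E:uct}
0\to\Ext(\Q_\ell/\Z_\ell,\K_n(R))\to\K_n(R;\Z_\ell)\to\Hom(\Q_\ell/\Z_\ell,\K_{n-1}(R))\to0.
\end{equation}
The last term is torsion free, and the map from $\K_n(R)$ to the middle term factors through the first.

\begin{lem}\label{L:completion}
Suppose that $\Hom(\Q/\Z,\K_m(R))=0$ for $m=n-1$ and $m=n$. Then the kernel and cokernel of $\K_n(R)\to\K_n(R;\Zhat)$ are uniquely divisible. If the hypothesis holds with $\Qp/\Zp$ in place of $\Q/\Z$, then the kernel and cokernel of $\K_n(R)\to\K_n(R;\Zp)$ are uniquely $p$-divisible.
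\end{lem}
\begin{proof}
Put $A=\K_n(R)$. By (\ref{E:uct}) we have $\K_n(R;\Zhat)=\Ext(\Q/\Z,A)$. Since $\Hom(\Q/\Z,A)=0$, the sequence
\[
0\to\Hom(\Q,A)\to A\to\Ext(\Q/\Z,A)\to\Ext(\Q,A)\to0
\]
is exact, and its outer terms are $\Q$-vector spaces. For the second assertion, replace $\Q$ by $\Z[1/p]$.
\end{proof}

\begin{thm}\label{T:QL}
Let $\ell$ be a prime. Let $R$ be $K$, or $\Ka$, or the ring $\OF[1/S]$, where $F$ is a totally imaginary number field and $S$ is a finite set of primes containing those above $\ell$. For $i\geq2$ there are isomorphisms, natural in $R$,
\[
\K_{2i-1}(R;\Z_\ell)\cong H^1(R,\Z_\ell(i)),\qquad \K_{2i-2}(R;\Z_\ell)\cong H^2(R,\Z_\ell(i)).
\]
\end{thm}
\begin{proof}
These rings have \'etale $\ell$-cohomological dimension at most $2$, and $H^0(R,\Z_\ell(j))=0$ for $j\neq0$. So the statement holds for \'etale $K$-theory by the descent spectral sequence of \cite{DF}. The comparison with algebraic $K$-theory is the Lichtenbaum--Quillen conjecture, which follows from the norm residue theorem \cite{Vo}. See \cite[Theorems VI.7.4 and VI.8.2]{We}, and \cite{RW} for $\ell=2$.
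\end{proof}

The fields $\Ka$ and $K$ have the same absolute Galois group by Krasner's lemma. Hence they have the same completed $K$-groups in degrees $\geq2$. Local duality and the local Euler characteristic formula give
\begin{equation}\label{E:completed}
\K_{2i}(K;\Zhat)\cong\Z/w_i(K)\quad(i\geq1),\qquad \K_{2i-1}(K;\Zhat)\cong\Z/w_i(K)\oplus\Zp^d\quad(i\geq2).
\end{equation}

Let $k$ be the residue field of $K$, and let $q$ be its order. Then $w_i(K)=(q^i-1)w_i^{(p)}(K)$. The localization sequence breaks into short exact sequences
\begin{equation}\label{E:loc}
0\to\K_n(\OK)\to\K_n(K)\to\K_{n-1}(k)\to0
\end{equation}
(see \cite[\S V.6]{We}), and for $i\geq1$ we have $\K_{2i}(k)=0$ and $\K_{2i-1}(k)\cong\Z/(q^i-1)$. Finally, by \cite[Theorem C]{HM97}, the cyclotomic trace is an isomorphism
\begin{equation}\label{E:trace}
\K_n(\Lambda;\Zp)\cong\tc_n(\Lambda;\Zp),\qquad n\geq0,
\end{equation}
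for every $\Zp$-algebra $\Lambda$ which is finitely generated as a module. In particular $\K_n(K;\Zp)\cong\tc_n(\OK;\Zp)$ for $n\geq2$, so that (\ref{E:intro}) is a case of (\ref{E:uct}).

\section{Twisted Selmer groups}\label{S:selmer}

\begin{conv}\label{C:setup}
In this section, $F$ is a totally imaginary number field and $v$ is a place of $F$ above $p$ such that
\[
[F:\Q]\geq2[F_v:\Qp]+4.
\]
We are given a finite free $\Zp$-module $T$ with a continuous action of $G_F$, unramified at almost all places, on which $G_{F(\mu_p)}$ acts through a pro-$p$ group. We also fix a prime $r$ not dividing $p(p-1)$; in particular $r$ is odd.
\end{conv}

Only the case $T=\Zp$ is needed for Theorems \ref{T:global} and \ref{T:main}.

Let $\cO$ be the ring of integers of $\Qp(\mu_{pr})$ and let $\kappa$ be its residue field. Fix a primitive $p$-th root of unity $\zeta\in\cO$. Then $\varpi=\zeta-1$ is a uniformizer.

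Let $S_0$ be the set of primes of $F$ which divide $p$ or at which $T$ is ramified. By the assumption on the degree, it contains a prime above $p$ other than $v$. By the Grunwald--Wang theorem \cite[(9.2.8)]{NSW}, there is a character $\psi:G_F\to\mu_r\subset\cO^\times$ which is trivial on $G_v$ and non-trivial on $G_w$ for every $w\in S_0\setminus\{v\}$. Let $S$ be the union of $S_0$ and the set of primes at which $\psi$ is ramified. Then
\begin{equation}\label{E:psi}
\psi|_{G_v}=1,\qquad \psi|_{G_w}\text{ has order $r$ for all }w\in S\setminus\{v\}.
\end{equation}
Let $F_\psi$ be the extension of $F$ cut out by $\psi$, and let $N_0$ be the extension cut out by $T/p^2T$ and $\mu_{p^2}$. The degree of $N_0$ over $F(\mu_p)$ is a power of $p$.

Let $J$ be the set of characters $\Gal(F(\mu_p)/F)\to\Fp^\times$. It has at most $p-1$ elements. For $\alpha\in J$, consider the one-dimensional $\kappa$-representations
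\[
M_\alpha=\kappa(\psi\alpha),\qquad M_\alpha^*=\kappa(\psi^{-1}\alpha^{-1}\omega),
\]
which are Cartier dual to each other. Since $r\nmid p-1$, (\ref{E:psi}) implies
\begin{equation}\label{E:h0}
H^0(F_w,M_\alpha)=H^0(F_w,M_\alpha^*)=0\qquad\text{for }w\in S\setminus\{v\}.
\end{equation}
In particular, neither module has non-zero $G_F$-invariants.

\begin{lem}\label{L:local}
Let $\lambda\notin S$ be a prime which splits completely in $N_0F_\psi$. Then $H^1(F_\lambda,M_\alpha)$ and $H^1(F_\lambda,M^*_\alpha)$ are both equal to the two-dimensional space $\Hom(G_\lambda,\kappa)$. Every line in this space is its own annihilator under the local Tate pairing.
\end{lem}
\begin{proof}
The group $G_\lambda$ acts trivially on both modules. As $\lambda\nmid p$ and $\mu_p\subset F_\lambda$, Kummer theory identifies $\Hom(G_\lambda,\kappa)$ with the two-dimensional space $F_\lambda^\times\otimes\kappa$. The pairing becomes a non-zero multiple of the Hilbert symbol. It is alternating, because $(x,x)=(x,-1)$ and $-1$ is a $p$-th power in $F_\lambda$. (For $p=2$ we use $\mu_4\subset F_\lambda$.)
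\end{proof}

\begin{defn}\label{D:twisting}
A \emph{twisting character} is a continuous homomorphism $a:G_F\to\Z/p$ with the following two properties.
\begin{enumerate}
\item[(1)] We have $a_w=0$ for all $w\in S$.
\item[(2)] Every prime at which $a$ is ramified splits completely in $N_0F_\psi$.
\end{enumerate}
Write $Q(a)$ for the set of primes at which $a$ is ramified, and put $S(a)=S\sqcup Q(a)$. Define
\begin{align*}
\Sel_a(M_\alpha)&=\{c\in H^1(G_{S(a)},M_\alpha)\mid c_v=0,\ c_\lambda\in\kappa a_\lambda\text{ for }\lambda\in Q(a)\},\\
\Sel^*_a(M^*_\alpha)&=\{x\in H^1(G_{S(a)},M^*_\alpha)\mid x_w=0\text{ for }w\in S\setminus\{v\},\ x_\lambda\in\kappa a_\lambda\text{ for }\lambda\in Q(a)\}.
\end{align*}
\end{defn}

The zero homomorphism is a twisting character. By Lemma \ref{L:local}, the local conditions defining the two groups are exact annihilators of each other at every place.

We recall the formula of Greenberg and Wiles \cite[(8.7.9)]{NSW}. Let $M$ be a finite-dimensional representation of $G_F$ over a finite field of characteristic $p$, with Cartier dual $M^*$. Let $\mathcal{L}_w\subset H^1(F_w,M)$ be subspaces, equal to the unramified subspace for almost all $w$. Then the Selmer groups defined by these subspaces and by their annihilators satisfy
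\begin{equation}\label{E:GW}
\dim H^1_{\mathcal L}(F,M)-\dim H^1_{\mathcal L^\perp}(F,M^*)=h^0(F,M)-h^0(F,M^*)+\sum_w\big(\dim\mathcal L_w-h^0(F_w,M)\big),
\end{equation}
where $h^0=\dim H^0$ and the sum includes the archimedean places.

\begin{lem}\label{L:nonzero}
For every twisting character $a$ and every $\alpha\in J$, we have $\Sel_a(M_\alpha)\neq0$.
\end{lem}
\begin{proof}
We evaluate the right-hand side of (\ref{E:GW}). The global terms vanish. The primes outside $S(a)$ contribute $0$, and each prime of $Q(a)$ contributes $1-1=0$. Each of the $[F:\Q]/2$ complex places contributes $-1$, and $v$ contributes $0$ or $-1$. For $w\in S\setminus\{v\}$, the local condition is all of $H^1(F_w,M_\alpha)$. By (\ref{E:h0}), local duality and the Euler characteristic formula, such a place contributes $[F_w:\Qp]$ if $w\mid p$, and $0$ otherwise. Hence
\[
\dim\Sel_a(M_\alpha)-\dim\Sel^*_a(M_\alpha^*)\geq\big([F:\Q]-[F_v:\Qp]\big)-\tfrac12[F:\Q]-1\geq1.\qedhere
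\]
\end{proof}

For a twisting character $a$, let $U(a)=H^1(G_{S(a)},\mu_p)$, which is a finite subgroup of $F^\times/F^{\times p}$. Put
\[
N(a)=N_0\big(U(a)^{1/p}\big).
\]
This field is Galois over $F$, and its degree over $F(\mu_p)$ is a power of $p$.

\begin{lem}\label{L:character}
Let $\lambda\notin S(a)$ be a prime which splits completely in $N(a)$. Then there is a homomorphism $b:G_F\to\Z/p$ which is ramified exactly at $\lambda$ and satisfies $b_w=0$ for all $w\in S(a)$.
\end{lem}
\begin{proof}
Consider two systems of local conditions for $\Z/p$. The first is zero at the primes of $S(a)$ and unramified elsewhere. The second is obtained from the first by imposing no condition at $\lambda$; this raises $\dim\mathcal L_\lambda$ from $1$ to $2$. The dual Selmer group of the first system is $U(a)$. That of the second consists of the elements of $U(a)$ which are $p$-th powers in $F_\lambda$, so it is again $U(a)$. By (\ref{E:GW}), the Selmer group of the second system is strictly larger than that of the first. Any element of the difference is a suitable $b$.
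\end{proof}

\begin{lem}\label{L:cheb}
Let $a$ be a twisting character. Let $c_1,\dots,c_m$ be non-zero classes in $H^1(G_{S(a)},-)$, each with coefficients in one of the modules $M_\alpha$ or $M_\alpha^*$, and suppose $m\leq p$. Then there is a prime $\lambda\notin S(a)$, split completely in $N(a)F_\psi$, such that $(c_j)_\lambda\neq0$ for all $j$.
\end{lem}
\begin{proof}
Put $N=N(a)F_\psi$. Since $[N(a):F]$ is prime to $r$, we have
\[
\Gal(N/F)=\Gal(N(a)/F)\times\Z/r.
\]
Let $M$ be one of the modules $M_\alpha$, $M_\alpha^*$. The factor $\Z/r$ has order prime to $p$ and acts on $M$ through a non-trivial character. So all its cohomology groups with coefficients in $M$ vanish, and $H^1(\Gal(N/F),M)=0$. By inflation and restriction, each $c_j$ therefore restricts to a non-zero homomorphism $G_N\to\kappa$. Its kernel is normal in $G_F$.

Let $\widetilde N$ be the fixed field of the intersection of these kernels, and put $H=\Gal(\widetilde N/N)$. The kernels define at most $p$ subgroups of $H$, each of index at least $p$. Their union has at most $p(|H|/p-1)+1<|H|$ elements. So there is $g\in H$ with $c_j(g)\neq0$ for all $j$. By the Chebotarev density theorem, there is a prime $\lambda\notin S(a)$, unramified in $\widetilde N$, whose Frobenius class in $\Gal(\widetilde N/F)$ contains $g$. This prime has the required properties.
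\end{proof}

\begin{prop}\label{P:kill}
There is a twisting character $a$ such that $\Sel^*_a(M_\alpha^*)=0$ for all $\alpha\in J$.
\end{prop}
\begin{proof}
Choose $a$ so that $\sum_\alpha\dim\Sel^*_a(M^*_\alpha)$ is minimal. Suppose that there is a non-zero class $y\in\Sel^*_a(M^*_\beta)$ for some $\beta\in J$. By Lemma \ref{L:nonzero}, we may choose a non-zero class $c^\alpha\in\Sel_a(M_\alpha)$ for each $\alpha\in J$. Together with $y$, these are at most $p$ classes. Let $\lambda$ be a prime given by Lemma \ref{L:cheb} for them, let $b$ be given by Lemma \ref{L:character}, and put $a'=a+b$. Then $a'$ is a twisting character, $Q(a')=Q(a)\sqcup\{\lambda\}$, and $a'_w=a_w$ for all $w\in S(a)$.

We claim that for every $\alpha\in J$,
\begin{equation}\label{E:drop}
\Sel^*_{a'}(M^*_\alpha)\subset\{x\in\Sel^*_a(M_\alpha^*)\mid x_\lambda=0\}.
\end{equation}
Let $x\in\Sel^*_{a'}(M_\alpha^*)$. The sum of the local invariants of $c^\alpha\cup x$ is zero. At every place other than $\lambda$, the two classes satisfy orthogonal local conditions. Hence $x_\lambda$ is orthogonal to $c^\alpha_\lambda$. The latter is unramified and non-zero, so $x_\lambda$ is unramified by Lemma \ref{L:local}. On the other hand, $x_\lambda$ is a multiple of the ramified homomorphism $a'_\lambda$. Thus $x_\lambda=0$, and (\ref{E:drop}) follows.

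Since $y_\lambda\neq0$, the right-hand side of (\ref{E:drop}) is a proper subspace of $\Sel^*_a(M^*_\alpha)$ when $\alpha=\beta$. This contradicts the minimality of $a$.
\end{proof}

\section{The approximation theorem}\label{S:approx}

We keep the notation of \S\ref{S:selmer}, and fix a twisting character $a$ as in Proposition \ref{P:kill}. Define characters $G_{S(a)}\to\cO^\times$ by
\[
\chi(g)=\zeta^{a(g)},\qquad\theta=\psi\chi.
\]
Fix $i\in\Z$, and put
\[
T_\theta=T(i)\otimes_{\Zp}\cO(\theta),\qquad A=\Hom(T(i),\mu_{p^\infty})\otimes_{\Zp}\cO(\theta^{-1}).
\]
A generator of the inverse different of $\cO$ identifies $A$ with the Cartier dual of $T_\theta$. Since $\chi\equiv1\bmod\varpi$ and $G_{F(\mu_p)}$ acts on $T(i)$ through a pro-$p$ group, every simple subquotient of $A[\varpi]$ is one of the modules $M_\alpha^*$.

\begin{lem}\label{L:vanish}
Let $y\in H^1(G_{S(a)},A)$. If $y_w=0$ for all $w\in S(a)\setminus\{v\}$, then $y=0$.
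\end{lem}
\begin{proof}
Let $B$ be a subquotient of the $\kappa[G_F]$-module $A[\varpi]$. For $\lambda\in Q(a)$ the group $G_\lambda$ acts trivially on $B$. Let $a_\lambda B\subset\Hom(G_\lambda,B)$ be the space of homomorphisms $g\mapsto a(g)m$ with $m\in B$, and put
\[
\Sel_a^*(B)=\{x\in H^1(G_{S(a)},B)\mid x_w=0\text{ for }w\in S\setminus\{v\},\ x_\lambda\in a_\lambda B\text{ for }\lambda\in Q(a)\}.
\]
We first show that $\Sel^*_a(B)=0$, by induction on the length of $B$. If $B$ is simple, this is Proposition \ref{P:kill}. Otherwise choose an exact sequence $0\to B'\to B\to B''\to0$ with $B'$ and $B''$ non-zero, and let $x\in\Sel^*_a(B)$. Its image lies in $\Sel_a^*(B'')=0$, so $x$ comes from a class $x'\in H^1(G_{S(a)},B')$. For $w\in S\setminus\{v\}$ we have $H^0(F_w,B'')=0$ by (\ref{E:h0}), and hence $x'_w=0$. For $\lambda\in Q(a)$ we have
\[
x'_\lambda\in\Hom(G_\lambda,B')\cap a_\lambda B=a_\lambda B'.
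\]
Thus $x'\in\Sel_a^*(B')=0$.

Now let $y$ be as in the lemma. It is killed by a power of $\varpi$, so we may assume $\varpi y=0$. The exact sequence
\begin{equation}\label{E:kummer}
0\to A[\varpi]\to A\xrightarrow{\ \varpi\ }A\to0
\end{equation}
shows that $y$ is the image of a class $x\in H^1(G_{S(a)},A[\varpi])$. For $w\in S(a)\setminus\{v\}$, the class $x_w$ is the image of some $m\in H^0(F_w,A)$ under the connecting map of (\ref{E:kummer}). If $w\in S\setminus\{v\}$, then $H^0(F_w,A)=0$ by (\ref{E:h0}), so $x_w=0$.

Suppose that $w=\lambda\in Q(a)$. Some element of the inertia group at $\lambda$ acts on $A$ as multiplication by $\zeta$, so $\varpi m=0$. Choose $m'\in A[\varpi^2]$ with $\varpi m'=m$. Since $\varpi^2$ divides $p^2$ and $\lambda$ splits completely in $N_0F_\psi$, the group $G_\lambda$ acts on $A[\varpi^2]$ through $\chi^{-1}$. Therefore
\[
x_\lambda(g)=gm'-m'=(\zeta^{-a(g)}-1)m'=-a(g)m\qquad(g\in G_\lambda).
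\]
We conclude that $x\in\Sel_a^*(A[\varpi])=0$.
\end{proof}

\begin{thm}\label{T:integral}
Let $F$, $v$, $T$ and $r$ be as in Convention \ref{C:setup}. There are a cyclic extension $F'$ of $F$, contained in $F_v$ and of degree dividing $rp$, and a finite set $S'$ of primes of $F'$, such that
\[
H^1(\cO_{F'}[1/S'],T(i))\to H^1(F_v,T(i))
\]
is surjective for all $i\in\Z$.
\end{thm}
\begin{proof}
By Poitou--Tate duality (\cite[(8.6.10)]{NSW} and a passage to the limit), the images of
\[
H^1(G_{S(a)},T_\theta)\to\bigoplus_{w\in S(a)}H^1(F_w,T_\theta)\quad\text{and}\quad H^1(G_{S(a)},A)\to\bigoplus_{w\in S(a)}H^1(F_w,A)
\]
are exact annihilators of each other. Suppose that $z\in H^1(F_v,A)$ annihilates the image of
\begin{equation}\label{E:locv}
H^1(G_{S(a)},T_\theta)\to H^1(F_v,T_\theta).
\end{equation}
Then there is $y\in H^1(G_{S(a)},A)$ with $y_v=z$ and $y_w=0$ for all other $w\in S(a)$. Lemma \ref{L:vanish} gives $z=0$. The image of (\ref{E:locv}) is a closed subgroup, so (\ref{E:locv}) is surjective by local duality.

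Let $F'$ be the extension cut out by $\theta$, and let $S'$ be the set of primes of $F'$ above $S(a)$. Neither depends on $i$. Since $\theta$ is trivial on $G_v$, we have $F'\subset F_v$. The map (\ref{E:locv}) factors as
\[
H^1(G_{S(a)},T_\theta)\xrightarrow{\mathrm{res}}H^1(\cO_{F'}[1/S'],T(i))\otimes_{\Zp}\cO\to H^1(F_v,T(i))\otimes_{\Zp}\cO.
\]
Hence the second arrow is surjective. The theorem follows because $\cO$ is faithfully flat over $\Zp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:approx}]
Put $K=F_v$, and regard all fields below as subfields of $\overline K$. Choose a $G_F$-stable lattice $T\subset V$, and a totally imaginary finite extension $F_1/F$ over which $T/pT$ is trivial. Let $L=F_1K$ be the completion of $F_1$ at the place determined by $F_1\subset\overline K$. By weak approximation and Krasner's lemma, $F_1$ has an extension $F_2$ of degree $6$ in which this place splits completely. Then $F_2\subset L$ and
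\[
[F_2:\Q]\geq6[L:\Qp]\geq2[L:\Qp]+4.
\]
Theorem \ref{T:integral}, applied to $F_2$, gives a number field $F_3\subset L$ such that every class in $H^1(L,V)$ is the localization of a class $x\in H^1(F_3,V)$ unramified outside a fixed finite set of primes.

Let $\widetilde F$ be the Galois closure of $F_3$ over $F$. Put $F'=\widetilde F\cap K$ and $\widetilde K=\widetilde FK$, so that $\widetilde K=\widetilde F\otimes_{F'}K$ and $L\subset\widetilde K$. The class $\mathrm{cor}_{\widetilde F/F'}\,\mathrm{res}_{\widetilde F/F_3}(x)$ is unramified outside a finite set $S'$ independent of $x$. Its image in $H^1(K,V)$ is $[\widetilde K:L]$ times the corestriction from $L$ to $K$ of the localization of $x$. Corestriction is surjective with $\Qp$-coefficients, so the theorem follows.
\end{proof}

\section{Structure of $\K_*(K)$}\label{S:structure}

\begin{proof}[Proof of Theorem \ref{T:global}]
Choose a monic separable polynomial $g\in\Qp[x]$ of degree $2d+4$ with an irreducible factor defining $K$. By weak approximation there is a monic $f\in\Q[x]$ of the same degree which is $p$-adically close to $g$, has no real root, and is Eisenstein at some other prime. By Krasner's lemma, $F_0=\Q[x]/(f)$ is a totally imaginary number field with a place whose completion is $K$. It has at least one other place above $p$.

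Apply Theorem \ref{T:integral} to $F_0$ and $T=\Zp$. We obtain a totally imaginary number field $F$ with $F_0\subset F\subset K$, of degree at most $2rp(d+2)$, and a finite set $S'$ of primes, such that
\[
H^1(\OF[1/S'],\Zp(i))\to H^1(K,\Zp(i))
\]
is surjective for all $i$. Let $v$ be the place of $F$ determined by $F\subset K$.

Let $i\geq2$. The $K$-groups of $\OF[1/S']$ are finitely generated \cite{Qu}, so $\K_n(\OF[1/S'];\Zp)=\K_n(\OF[1/S'])\otimes\Zp$. The map $\K_{2i-1}(\OF)\to\K_{2i-1}(\OF[1/S'])$ is surjective, since $\K_{2i-2}$ of a finite field is zero. By Theorem \ref{T:QL},
\[
\K_{2i-1}(\OF)\otimes\Zp\to\K_{2i-1}(K;\Zp)=\tc_{2i-1}(\OK;\Zp)
\]
is therefore surjective.

In even degrees, the localization sequence and Theorem \ref{T:QL} give $\K_{2i-2}(\OF)\otimes\Zp\cong H^2(\OF[1/p],\Zp(i))$. Consider the end of the Poitou--Tate sequence
\[
H^2(\OF[1/p],\Zp(i))\to\bigoplus_{w\mid p}H^2(F_w,\Zp(i))\to H^0(F,\Qp/\Zp(1-i))^\vee\to0.
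\]
Each summand in the middle maps onto the last term, because the dual map is an inclusion of invariants. There is a place $w\mid p$ other than $v$. Hence any class at $v$ can be completed, by a class at $w$, to the image of a global class. This proves surjectivity in degree $2i-2$.
\end{proof}

\begin{prop}\label{P:nodiv}
Let $E$ be $K$ or $\Ka$. Then $\Hom(\Q/\Z,\K_n(E))=0$ for all $n\geq1$. Consequently, for $n\geq2$ the kernel and cokernel of $\K_n(E)\to\K_n(K;\Zhat)$ are uniquely divisible.
\end{prop}
\begin{proof}
By (\ref{E:uct}), the group $\Hom(\Q_\ell/\Z_\ell,\K_n(E))$ is a torsion free quotient of $\K_{n+1}(E;\Z_\ell)=\K_{n+1}(K;\Z_\ell)$. For $\ell\neq p$ the latter is finite by (\ref{E:completed}), so the quotient is zero. For $\ell=p$, the quotient map is $\Zp$-linear and kills the image of $\K_{n+1}(E)$. The field $F$ of Theorem \ref{T:global} is contained in $E$, so this image spans $\K_{n+1}(K;\Zp)$. Hence the quotient is zero in this case too. The last assertion follows from Lemma \ref{L:completion}.
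\end{proof}

\begin{lem}\label{L:dimension}
For $n\geq1$, the dimension of $\K_n(K)\otimes\Q$ is the cardinality $\mathfrak c$ of the continuum.
\end{lem}
\begin{proof}
The space $B\GL(K)^+$ has a model with $\mathfrak c$ cells, which gives the upper bound. The Dennis trace $\K_n(K)\to\mathrm{HH}_n(K/\Q)=\Omega^n_{K/\Q}$ sends a symbol $\{x_1,\dots,x_n\}$ to a non-zero rational multiple of $d\log x_1\wedge\dots\wedge d\log x_n$. A transcendence basis of $K$ over $\Q$ has cardinality $\mathfrak c$, and its $n$-element subsets give linearly independent forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $E$ be $K$ or $\Ka$, and let $n\geq2$. By Proposition \ref{P:nodiv}, the kernel $D_n(E)$ of $\K_n(E)\to\K_n(K;\Zhat)$ is uniquely divisible, so it is a direct summand. The cokernel is torsion free, so the image contains the torsion subgroup of $\K_n(K;\Zhat)$.

For $n=2i$, this and (\ref{E:completed}) give
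\[
\K_{2i}(E)\cong\Z/w_i(K)\oplus D_{2i}(E).
\]
We have $D_{2i}(K)\cong\Qc$ by Lemma \ref{L:dimension}. The formula for $\K_{2i}(\OK)$ follows from (\ref{E:loc}), since $w_i(K)=(q^i-1)w_i^{(p)}(K)$. This proves (1). The groups $\K_{2i}$ of number fields are torsion by Borel's theorem \cite{Bo} and the localization sequence. Hence $D_{2i}(\Ka)=0$, which proves (3).

For $n=2i-1$ we get in the same way
\[
\K_{2i-1}(K)\cong\Z/w_i(K)\oplus A\oplus D_{2i-1}(K),
\]
where $A$ is the image of $\K_{2i-1}(K)$ in $\Zp^d$. The quotient $\Zp^d/A$ is the cokernel in Proposition \ref{P:nodiv}. It is thus uniquely divisible, and in particular $A$ is dense. By Proposition \ref{P:rigid}, $A$ equals the image $A_i(K)$ of the countable group $\K_{2i-1}(\Ka)$. Lemma \ref{L:dimension} now gives $D_{2i-1}(K)\cong\Qc$. Finally, $\K_{2i-1}(\OK)=\K_{2i-1}(K)$ by (\ref{E:loc}). This proves (2).
\end{proof}

\begin{rem}
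By Proposition \ref{P:nodiv}, the groups $\K_{2i-1}(K)$ and $\K_{2i-1}(K;\Zhat)$ have the same finite quotients. So for $i\geq2$, local duality identifies the group of all characters of finite order of $\K_{2i-1}(K)$ with $H^1(K,\Q/\Z(1-i))$. The same statement for $i=1$ is local class field theory.
\end{rem}

\section{Orders and linear groups}\label{S:orders}

\begin{thm}\label{T:orders}
Let $\Lambda$ be a $\Zp$-order in a finite-dimensional semisimple $\Qp$-algebra $B$, and let $n\geq2$. Then the kernel and cokernel of the cyclotomic trace
\[
\K_n(\Lambda)\to\tc_n(\Lambda;\Zp)
\]
are uniquely $p$-divisible. The $p$-primary torsion subgroup of $\K_n(\Lambda)$ is finite, and for even $n$ it maps isomorphically onto $\tc_n(\Lambda;\Zp)$.
\end{thm}
\begin{proof}
We first check that the fiber of $\K(\Lambda)\to\K(B)$ has finite homotopy groups in positive degrees. Choose a maximal order $\Lambda'\supset\Lambda$ and an ideal $I=p^s\Lambda'\subset\Lambda$. The fiber of $\K(\Lambda')\to\K(B)$ is a finite product of $K$-theory spectra of finite fields. By the main theorem of Land and Tamme \cite{LT}, the fiber of $\K(\Lambda)\to\K(\Lambda')$ is that of a map $\K(\Lambda/I)\to\K(C)$, where $C$ is a ring spectrum with underlying spectrum $\Lambda/I\otimes^L_\Lambda\Lambda'$. Both $\Lambda/I$ and $C$ are connective with finite homotopy groups. Any such ring spectrum $R$ has finite $K$-groups in positive degrees. Indeed, the reduced homology groups of each $B\GL_N(R)$ are finite, and they stabilize with $N$ by the twisted stability theorems of \cite{Dw} and \cite{vdK}.

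Let $Z$ be the center of $B$, a product of $p$-adic fields. The kernel of the transfer $\K_m(B)\to\K_m(Z)$ has finite exponent: if $B$ is simple, then the bimodule $B\otimes_ZB$ is a sum of $[B:Z]$ copies of $B$. Hence the kernel of $\K_m(\Lambda)\to\K_m(Z)$ has finite exponent for $m\geq1$. Proposition \ref{P:nodiv} gives $\Hom(\Qp/\Zp,\K_m(\Lambda))=0$ for $m\geq1$. The first assertion now follows from Lemma \ref{L:completion} and (\ref{E:trace}).

It follows that the trace is bijective on $p$-primary torsion subgroups. By Hesselholt--Larsen--Lindenstrauss \cite{HLL}, we have $\K_n(B;\Zp)\cong\K_n(Z;\Zp)$ for $n\geq1$. Together with the first paragraph and (\ref{E:completed}), this shows that for $n\geq2$ the $\Zp$-module $\tc_n(\Lambda;\Zp)$ is finitely generated, and finite if $n$ is even.
\end{proof}

Next we consider the stable special linear group.

\begin{thm}\label{T:SL}
Let $F$ be as in Theorem \ref{T:global}. For every $n$, the restriction map
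\[
H^n(\SL(\OK),\Zp)\otimes\Q\to H^n(\SL(\OF),\Qp)
\]
is injective, and the $p$-primary torsion subgroup of $H_n(\SL(\OK),\Z)$ is finite.
\end{thm}
\begin{proof}
The spaces $B\SL(\OF)^+$ and $X=B\SL(\OK)^+$ are simply connected infinite loop spaces, whose homotopy groups are the $K$-groups in degrees $\geq2$. For each $i\geq2$, choose $d$ elements of $\K_{2i-1}(\OF)$ whose images form a basis of $\tc_{2i-1}(\OK;\Zp)\otimes\Q$. Let $P$ be the weak product of the corresponding spheres. Multiplication gives maps
\[
P\to B\SL(\OF)^+\to X.
\]
The composite, after $p$-completion, induces maps of finitely generated $\Zp$-modules on homotopy groups, and these are rational isomorphisms. So the fiber of $P^\wedge_p\to X^\wedge_p$ is connected with finite homotopy groups. By the Serre spectral sequence,
\[
H^n(X,\Zp)\otimes\Q\to H^n(P,\Zp)\otimes\Q=H^n(P,\Qp)
\]
is an isomorphism. It factors through $H^n(X,\Qp)$ and $H^n(\SL(\OF),\Qp)$. This proves the first assertion, and shows that the kernel of $H^{n+1}(X,\Zp)\to H^{n+1}(X,\Qp)$ is torsion.

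This kernel contains $\Ext(H_n(X,\Z),\Zp)$. A copy of $\Qp/\Zp$ in $H_n(X,\Z)$ would be a direct summand, and would contribute a copy of $\Zp$ to this group. So there is no such copy. The mod $p$ homology of $X$ is finite in each degree, since the homotopy groups of $X^\wedge_p$ are finitely generated over $\Zp$. Hence $H_n(X,\Z)[p]$ is finite. A $p$-primary torsion group with finite $p$-torsion and without non-zero divisible subgroups is finite.
\end{proof}

\section{Consequences for motives}\label{S:motivic}

Call a finite-dimensional $\Qp$-representation of $G_K$ \emph{mixed Tate} if it has a finite decreasing filtration by subrepresentations whose $j$-th graded piece is a sum of copies of $\Qp(j)$. For a number field $F$, let $\mathrm{MT}(F)$ be the Tannakian category of mixed Tate motives over $F$ \cite{DG}. Its fundamental group is an extension of $\mathbb G_m$ by a free pro-unipotent group, and
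\[
\Ext^1_{\mathrm{MT}(F)}(\Q(0),\Q(j))=\K_{2j-1}(F)\otimes\Q\qquad(j\geq1).
\]
A mixed Tate motive with $\Qp$-coefficients is a finite-dimensional representation of this fundamental group over $\Qp$.

\begin{thm}\label{T:MT}
Let $F$ be as in Theorem \ref{T:global}. Every mixed Tate representation of $G_K$ is the restriction of the $p$-adic realization of a mixed Tate motive over $F$ with $\Qp$-coefficients.
\end{thm}
\begin{proof}
The filtration on a mixed Tate representation is unique, and these representations form a Tannakian category. Taking the associated graded identifies it with the category of finite-dimensional graded representations of a graded pro-nilpotent Lie algebra $\mathfrak u_K$. The weight $j$ part of the abelianization of $\mathfrak u_K$ is dual to $H^1(K,\Qp(j))$, for $j\geq1$. Let $\mathfrak u_F$ be the corresponding Lie algebra of $\mathrm{MT}(F)$, with scalars extended to $\Qp$. Realization induces a graded homomorphism $\mathfrak u_K\to\mathfrak u_F$. On abelianizations it is dual to the regulator maps
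\[
\K_{2j-1}(F)\otimes\Qp\to H^1(K,\Qp(j)).
\]
These are surjective, by Theorem \ref{T:global} for $j\geq2$ and by the density of $F$ in $K$ for $j=1$.

Hence a minimal system of homogeneous generators of $\mathfrak u_K$ maps to part of a system of free generators of $\mathfrak u_F$. Sending these back to the generators of $\mathfrak u_K$, and the remaining free generators to zero, defines a graded retraction $\mathfrak u_F\to\mathfrak u_K$. So every graded representation of $\mathfrak u_K$ extends to $\mathfrak u_F$.
\end{proof}

For varieties over $K$, the torsion in motivic cohomology can be infinite, as Asakura and Saito \cite{AS} showed for certain generic surfaces. For varieties defined over number fields, and in large weight, Theorem \ref{T:approx} reduces finiteness to a global conjecture.

\begin{prop}\label{P:varieties}
Let $X$ be a smooth projective variety of dimension $m$ over a number field $F$ which is dense in $K$. Let $i\geq m+2$ and $j\geq1$, and put $V=H^{j-1}(X_{\overline F},\Qp(i))$. Suppose that for every finite extension $F'$ of $F$ in $K$, the image of the regulator
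\[
\HM^j(X_{F'},\Z(i))\otimes\Qp\to H^1(F',V)
\]
contains all classes which are unramified at almost all places. Then the $p$-primary torsion subgroup of $\HM^{j+1}(X_K,\Z(i))$ is finite.
\end{prop}

The hypothesis is predicted by \cite[Conjecture 5.3]{BK}. It holds for $m=0$ by Theorem \ref{T:QL}. We do not prove any new case of it.

\begin{proof}
Give $\Qp(1)$ Hodge--Tate weight $1$. Then all Hodge--Tate weights of $H^*(X_{\overline K},\Qp(i))$ are at least $2$. So these representations have no $H^0$ over $K$ and, by local duality, no $H^2$. Hence $H^j(X_K,\Qp(i))=H^1(K,V)$. By Theorem \ref{T:approx} and the hypothesis, this space is spanned by the image of $\HM^j(X_K,\Z(i))$.

The function fields of the components of $X_K$ have $p$-cohomological dimension at most $m+2\leq i$. By the norm residue theorem, the motivic and \'etale cohomology of $X_K$ with coefficients in $\Z/p^s(i)$ therefore agree in all degrees. These groups are finite, so $\HM^{j+1}(X_K,\Z(i))[p]$ is finite, and there is an exact sequence
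\[
0\to\varprojlim_s\HM^j(X_K,\Z(i))/p^s\to H^j(X_K,\Zp(i))\to\Hom(\Qp/\Zp,\HM^{j+1}(X_K,\Z(i)))\to0.
\]
The last term is torsion free, and it is torsion by the first paragraph. So it vanishes, and we conclude as in the proof of Theorem \ref{T:SL}.
\end{proof}

\appendix
\section{Rigidity of the $p$-adic regulator}\label{S:app}

We prove the statement used in \S\ref{S:structure} to identify the group $A_i(K)$. For a smooth scheme $X$ over a field of characteristic zero, there are natural \'etale Chern classes
\[
c:\K_{2i-1}(X)\to H^1(X,\Qp(i))
\]
with values in continuous \'etale cohomology \cite{So79}, \cite{Ja}. For $X=\mathrm{Spec}(K)$ and $i\geq2$, the map $c$ is a non-zero rational multiple of the one given by Theorem \ref{T:QL}.

\begin{prop}\label{P:rigid}
For $i\geq2$, the groups $\K_{2i-1}(\Ka)$ and $\K_{2i-1}(K)$ have the same image in $H^1(K,\Qp(i))$.
\end{prop}
\begin{proof}
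An element of $\K_{2i-1}(K)$ comes from an element $x\in\K_{2i-1}(B)$, where $B\subset K$ is a finitely generated $\Q$-algebra. After localizing $B$, we may assume that it is smooth. Let $F$ be the algebraic closure of $\Q$ in $B$. Then $X=\mathrm{Spec}(B)$ is smooth and geometrically connected over the number field $F$, and there is an exact sequence
\[
H^1(F,\Qp(i))\to H^1(X,\Qp(i))\to H^1(X_{\overline F},\Qp(i))^{G_F}.
\]
At almost all primes of $F$, the Frobenius weights of $H^1(X_{\overline F},\Qp)$ are $1$ and $2$. As $i\geq2$, the last term vanishes. Hence $c(x)$ is pulled back from $F$, and its pullback along an $F$-algebra map $B\to K$ does not depend on the map.

It remains to find such a map with values in $\Ka$. Choose \'etale coordinates on $X$ near the given $K$-point. By the inverse function theorem and the density of $\Ka$ in $K$, there is a nearby $K$-point at which the coordinates take values in $\Ka$. This point is algebraic over $F$, so it is defined over $\Ka$.
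\end{proof}

\end{document}
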